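\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[british]{babel}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bs}{\bm{\sigma}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\sfq}{\mathsf{q}}
\newcommand{\sfy}{\mathsf{y}}
\newcommand{\tp}{\intercal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}
\title{The entropy of a spin glass out of equilibrium:\\ A replica formula for mean-field dynamics}
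\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Dynamical mean-field theory describes the local observables of a spin glass after a quench, but it does not give the Shannon entropy of the state. We prove that for the Glauber dynamics of the Sherrington--Kirkpatrick model, started from a random configuration, the entropy per spin has a thermodynamic limit at every temperature and every fixed time, and we compute this limit. The result rests on a replica symmetric formula for the entropy of an arbitrary site-by-site observation of a discrete-time dynamics with Gaussian couplings of any degree of symmetry. The order parameter is the overlap matrix of two trajectories and of their responses, and the proof needs no convexity of the potential. As a second application we find the limiting posterior law of the hidden spins in a partially observed kinetic Ising model. For symmetric couplings this problem was left open by Bachschmid-Romano and Opper, even at the level of the replica method.
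\end{abstract}

\tableofcontents

\section{Introduction}

Prepare a spin glass in a random configuration and put it in contact with a heat bath. For a given sample of the couplings, its state at time $t$ is a probability distribution on $2^N$ configurations. The Shannon, or Gibbs, entropy of this distribution is a basic quantity of non-equilibrium thermodynamics. Together with the energy, it measures the entropy produced since the quench and the distance that remains to equilibrium.

For the Sherrington--Kirkpatrick (SK) model \cite{SK}, the energy, the correlations and the responses are given by \emph{dynamical mean-field theory} \cite{SZ,Sommers,EO}, which is now rigorous in many settings \cite{BAG,Grunwald,CCM,DGPZ}. This theory concerns averages of local observables, and the entropy is not of this kind. In zero field each spin is unbiased at all times, so that the whole loss of entropy is carried by correlations. Moreover, the probability of the present configuration is a sum over all past trajectories, and is thus itself a disordered partition function. In the physics literature the entropy has been approached through additional hypotheses, such as equipartition in macroscopic shells \cite{CS} or quasi-equilibrium \cite{FV}. The exact results on the asymmetric model in \cite{AIS} concern the steady-state rate of entropy production, which involves only one-step transition probabilities. To our knowledge neither a formula for the entropy per spin at time $t$ nor the existence of its limit was available.

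The same sum over trajectories appears in statistical inference, when one records some of the units of a network and wants to reconstruct the others \cite{DR,BRO,BHTR}. For the kinetic Ising model with independent couplings, Bachschmid-Romano and Opper computed the optimal error with the replica method. They pointed out that symmetric couplings bring in response functions and two-time order parameters, and left that case open \cite[Section 6]{BRO}. Rigorous replica formulas are known for generalised linear models \cite{GLM}, for their multi-layer versions \cite{Gabrie,CX} and for finite-rank tensors \cite{CMX}. In all these models each random matrix is used once. In a spin glass the same matrix acts at every step, and by symmetry each spin feels the reaction to its own past.

In this paper we solve both problems. We prove a replica symmetric formula for a general discrete-time dynamics with symmetric, partially symmetric or independent Gaussian couplings, observed through any function of the single-site trajectories. From it we deduce the entropy of the continuous-time Glauber dynamics and the posterior law of hidden spins. There is no restriction on the temperature. In particular the entropy is replica symmetric even when the equilibrium state is not. The time horizon is arbitrary but fixed as $N\to\infty$; we make no claim about times that grow with $N$.

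The main obstacle is that neither the interaction term nor the single-site term of the potential is convex. What remains is a monotonicity in the positive semidefinite order. For the upper bound we average over a small random perturbation, so that a Harris inequality \cite{Harris} gives a sign to the fluctuations of the overlap. We then steer the interpolation so that it ends in the cone where the single-site term lies above its tangent plane. Letting the path depend on the current overlap is the adaptive interpolation of Barbier and Macris \cite{BM}. Monotonicity has been used in place of convexity for equilibrium spin glasses, by Mourrat \cite{Mourrat} and, with an adaptive path, by Camilli, Contucci and Mingione \cite{CCMi}. The lower bound is a cavity argument of Aizenman--Sims--Starr type \cite{ASS}, which produces a critical point as in \cite{CM}.

Section~\ref{sec:main} states the general formula (Theorem~\ref{thm:main}) and proves it from a few concentration estimates. Section~\ref{sec:glauber} treats the Glauber dynamics (Theorem~\ref{thm:glauber}) and Section~\ref{sec:hidden} the hidden spins (Theorem~\ref{thm:hidden}). The concentration estimates are proved in Sections~\ref{sec:overlap}, \ref{sec:self} and \ref{sec:free}. Only classical tools of probability are used without proof.

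\section{A replica formula for parallel dynamics: Main ideas}\label{sec:main}

We write $P\cdot Q=\sum_{a,b}P_{ab}Q_{ab}$ for matrices, $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm and $\preceq$ for the positive semidefinite order. Collections indexed by the $N$ sites are in boldface. The binary entropy function is $H_2$. The letter $c$ stands for positive constants that do not depend on $N$.

\subsection{Randomly coupled dynamics: Setting and main result}

Fix $T\ge1$ and $\eta\in[-1,1]$. The couplings $J_{ij}$ are centred Gaussian variables with
\begin{equation}\label{eq:J}
\EE[J_{ij}J_{kl}]=\frac1N\big(\delta_{ik}\delta_{jl}+\eta\,\delta_{il}\delta_{jk}\big).
\end{equation}
They are symmetric for $\eta=1$ and independent for $\eta=0$. Site $i$ has a trajectory $\sigma_i=(\sigma_i(0),\dots,\sigma_i(T))$, whose entries belong to finite alphabets. At time $t<T$ it emits a real number $x_i(t)$, which is a fixed function of $\sigma_i(0),\dots,\sigma_i(t)$, and it receives the field
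\[
h_i(t)=\sum_{j=1}^NJ_{ij}x_j(t).
\]
The initial states are i.i.d.\ with law $w_0$. At each step the sites draw their next states independently, from a kernel $w_{t+1}(\,\cdot\,|\,\sigma_i(0),\dots,\sigma_i(t);h_i(0),\dots,h_i(t))$. We assume that the $w_t$ are positive, that $\ln w_t$ is smooth in the fields with bounded derivatives of each order $\ge1$, and that $x(0),\dots,x(T-1)$ are linearly independent functions of the trajectory.

One observes $Y_i=\sfy(\sigma_i)$, for a fixed function $\sfy$. Noisy observations are included, since independent randomness can be appended to $\sigma(T)$. Our object is the conditional entropy per site,
\[
f_N:=\frac1NH(\bY|J)=-\frac1N\EE\ln\PP(\bY|J).
\]
For example, $\sfy(\sigma)=\sigma(T)$ gives the entropy of the state at time $T$.

Let $W_t=w_0w_1\cdots w_t$ and $W=W_T$, seen as functions of one trajectory $\sigma$ and of $h\in\mathbb{R}^T$. Define
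\[
g:=\nabla_h\ln W(\sigma|h),\qquad v:=(x,g)\in\mathbb{R}^{2T}.
\]
The vector $v$ is bounded. We label the blocks of vectors and matrices of size $2T$ by $x$ and $g$.

The \emph{mean-field process} is a single site that evolves in the field $h=\zeta+\eta Gx$. Here $\zeta\sim\cN(0,C)$, the matrix $G$ is strictly lower triangular, and
\begin{equation}\label{eq:dmft}
C=\EE_*[xx^\tp],\qquad G=\EE_*[xg^\tp],
\end{equation}
where $\EE_*$ is the expectation for this process. For a fixed $a$, the ratio $W_t(\sigma|h+a)/W_t(\sigma|h)$ is a mean-one martingale in $t$. Differentiating in $a$ shows that $\nabla\ln W_t$ and $\nabla^2W_t/W_t$ are centred martingales. Hence $\EE_*[xg^\tp]$ is strictly lower triangular, and the leading blocks of $C$ and $G$ up to index $t$ involve only the process up to time $t$. So \eqref{eq:dmft} has a unique solution, built by induction on $t$. Every trajectory has positive probability, and therefore $C\succ0$. We set
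\[
\Sigma:=\EE_*[vv^\tp],\qquad \Gamma:=\begin{pmatrix}C&G\\G^\tp&0\end{pmatrix}.
\]

Next we define a \emph{single-site estimation problem}. Let $\Lambda\succeq0$ be a matrix of size $2T$ with $\Lambda^{gg}\preceq C$. Draw independent $\tilde u\sim\cN(0,\Lambda)$ and $\zeta\sim\cN(0,C-\Lambda^{gg})$, and run one site in the field $h=\tilde u^g+\zeta+\eta Gx$. This is again the mean-field process. One observes $y=\sfy(\sigma)$ and $u=\tilde u+\Lambda(x,0)$. A Gaussian shift shows that, with respect to the counting measure times $\cN(0,\Lambda)$, the pair $(y,u)$ has the density
\[
Z(y,u)=\sum_{\sigma:\,\sfy(\sigma)=y}e^{u^x\cdot x-\frac12x\cdot\Lambda^{xx}x}\;\EE_\zeta W\big(\sigma\,\big|\,u^g+\zeta+(\eta G-\Lambda^{gx})x\big).
\]
Put
\[
\psi(\Lambda):=\EE\ln Z(y,u),\qquad \sfq(\Lambda):=\EE[mm^\tp],\quad\text{where } m=\EE[v\,|\,y,u].
\]
Both functions are continuous, and $0\preceq\sfq(\Lambda)\preceq\Sigma$.

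Finally, for a matrix $Q$ of size $2T$, let
\begin{equation}\label{eq:xi}
\xi(Q):=Q^{xx}\cdot Q^{gg}+\eta\,Q^{xg}\cdot Q^{gx},\qquad
AQ:=\nabla\xi(Q)=\begin{pmatrix}Q^{gg}&\eta Q^{gx}\\ \eta Q^{xg}&Q^{xx}\end{pmatrix}.
\end{equation}
The linear map $A$ is self-adjoint and $\xi(Q)=\frac12Q\cdot AQ$. It is a convex combination of the conjugations by $\big(\begin{smallmatrix}0&I\\\pm I&0\end{smallmatrix}\big)$. Hence $AQ\succeq0$ and $\xi(Q)\ge0$ whenever $Q\succeq0$. The \emph{replica symmetric (RS) potential} is
\[
f_{\rm RS}(p):=\tfrac12\xi(p)-\psi(Ap),\qquad 0\preceq p\preceq\Sigma,
\]
and we call $p$ a \emph{fixed point} if $p=\sfq(Ap)$.

\begin{thm}[RS formula for the entropy of a dynamics]\label{thm:main}
The set of fixed points is compact and non-empty, and
\begin{equation}\label{eq:main}
\lim_{N\to\infty}f_N=\min_{p\,=\,\sfq(Ap)}f_{\rm RS}(p).
\end{equation}
Moreover $-N^{-1}\ln\PP(\bY|J)$ converges in $L^2$ to the same limit.
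\end{thm}

\begin{proof}
Compactness follows from the continuity of $\sfq$. Existence and \eqref{eq:main} are Propositions~\ref{prop:upper} and \ref{prop:lower} below. The last claim then follows from Proposition~\ref{prop:free}.
\end{proof}

\begin{remark}[Meaning of the order parameter]
The block $p^{xx}$ is the two-time overlap of two trajectories drawn from the posterior, and $p^{gg}$ is the overlap of their responses. The mixed block $p^{xg}$ enters only when $\eta\ne0$. The term $(\eta G-\Lambda^{gx})x$ in $Z$ is the retarded reaction of the network, from which the part that the observer already knows has been removed.
\end{remark}

\subsection{The interpolating model}

The parameters are $r\in[0,1]^N$, with average $\bar r$, and matrices $\Lambda_1,\dots,\Lambda_N$. They are \emph{admissible} if
\[
\Lambda_i\succeq0,\qquad \Lambda_i^{gg}\preceq(1-r_i\bar r)C\qquad\text{for all }i.
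\]
Let $J^r_{ij}=\sqrt{r_ir_j}\,J_{ij}$. Draw independent $\tilde u_i\sim\cN(0,\Lambda_i)$ and $\zeta_i\sim\cN(0,(1-r_i\bar r)C-\Lambda_i^{gg})$, and run the dynamics in the fields
\begin{equation}\label{eq:fields}
h_i=\sum_jJ^r_{ij}x_j+\tilde u_i^g+\zeta_i+\eta(1-r_i\bar r)Gx_i.
\end{equation}
One observes $J$, the vectors $u_i=\tilde u_i+\Lambda_i(x_i,0)$ and the values $Y_i=\sfy_i(\sigma_i)$. The observation function may now depend on the site. Note that the law of $(\bs,\bh)$ does not depend on the $\Lambda_i$.

Let $\EE_0$ be the expectation when $J$ has the law \eqref{eq:J} and the $u_i\sim\cN(0,\Lambda_i)$ are independent of it and of each other. Set $K_i:=(1-r_i\bar r)A\Gamma-\Lambda_i$, so that $K_i^{gg}$ is the covariance of $\zeta_i$. For a function $\phi(\bs,\bh)$ define
\begin{equation}\label{eq:bracket}
[\phi]:=\sum_{\bs}\prod_ie^{u_i^x\cdot x_i+\frac12x_i\cdot K_i^{xx}x_i}\;\EE_{\bm\zeta}\,\phi(\bs,\bh),\qquad h_i=\sum_jJ^r_{ij}x_j+u_i^g+K_i^{gx}x_i+\zeta_i.
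\end{equation}
Write $\bW=\prod_iW(\sigma_i|h_i)$, and let $\mathbf 1_{\by}$ be the indicator that $\bs$ produces the observations $\by$. By the same Gaussian shift as before, $Z:=[\mathbf 1_{\by}\bW]$ is the density of $(\bY,J,\bu)$ with respect to the counting measure times the law under $\EE_0$. The posterior mean of $\phi$ is $\langle\phi\rangle:=[\mathbf 1_{\by}\phi\bW]/Z$. We put
\[
F:=\frac1N\EE\ln Z,\qquad m_i:=\langle v_i\rangle,\qquad Q_a:=\frac1N\sum_ia_i\,v_iv_i'^\tp\quad(a\in\mathbb{R}^N),
\]
where $v_i$ and $v_i'$ come from two independent samples of the posterior. The \emph{overlap} is $Q:=Q_{(1,\dots,1)}$, and its mean is $q:=\EE\langle Q\rangle=N^{-1}\sum_i\EE[m_im_i^\tp]$. Observe that
\begin{equation}\label{eq:FH}
NF=-H(\bY|J,\bu)+\text{a term that does not depend on the }\sfy_i.
\end{equation}

In the \emph{homogeneous} model $r_i=\sqrt s$, $\Lambda_i=\Lambda$ and $\sfy_i=\sfy$, and we write $F_N(s,\Lambda)$ and $q_N(s,\Lambda)$. Its two ends are the original dynamics and the single-site problem:
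\[
F_N(1,0)=-f_N,\qquad F_N(0,\Lambda)=\psi(\Lambda).
\]

\subsection{Free energy change along an interpolation path}

From now on, terms $o(1)$ tend to zero as $N\to\infty$, uniformly over the observation functions and over admissible parameters with $\max_i|\Lambda_i|$ below any fixed bound.

\begin{lemma}[Sum rule]\label{lem:sum}
Along a $C^1$ path of admissible parameters,
\begin{equation}\label{eq:sum}
\dot F=\frac12\EE\langle Q_{\dot r}\cdot AQ_r\rangle+\frac1{2N}\sum_i\dot\Lambda_i\cdot\EE[m_im_i^\tp]+\|r\|_\infty\|\dot r\|_\infty\,o(1).
\end{equation}
\end{lemma}

The proof is in Section~\ref{sec:sumproof}. For the homogeneous model, \eqref{eq:sum} gives
\begin{equation}\label{eq:hom}
\partial_sF_N=\tfrac12\EE\langle\xi(Q)\rangle+o(1),\qquad \nabla_\Lambda F_N=\tfrac12q_N,\qquad \nabla\psi=\tfrac12\sfq.
\end{equation}
In particular $F_N$ and $\psi$ are Lipschitz, uniformly in $N$. The next two lemmas are proved in Section~\ref{sec:overlap}.

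\begin{lemma}[Monotonicity]\label{lem:mono}
If the $\Lambda_i$ increase in the order $\preceq$, so does each $\EE[m_im_i^\tp]$. Hence $F$ is convex along every segment on which all $\dot\Lambda_i\succeq0$ and $r$ is fixed. Moreover $q\preceq\Sigma+o(1)I$.
\end{lemma}

\begin{lemma}[Overlap concentration]\label{lem:overlap}
Fix $\delta>0$. Suppose that the parameters stay admissible when $\delta I$ is added to every $\Lambda_i$, and let $\omega$ be the resulting increase of $\tr q$. Then
\[
\EE\langle|Q-q|^2\rangle\le c\sqrt\omega+o(1),
\]
where $c$ does not depend on $\delta$.
\end{lemma}

\subsection{Upper bound}

The following algebraic lemma, proved in Appendix~\ref{app:velocity}, provides the velocity of the path. The constraint on $k^{gg}$ says that we cannot reveal more of the field than has been taken out of the couplings.

\begin{lemma}[Choice of the velocity]\label{lem:velocity}
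Let $0\preceq p\preceq\Sigma$ and $\varepsilon>0$. There is a continuous map $k$ on $\{0\preceq q\preceq\Sigma\}$ such that
\[
k(q)\succeq0,\qquad k(q)^{gg}\preceq C-p^{xx},\qquad (q-p)\cdot k(q)\le\xi(q-p)+\varepsilon.
\]
\end{lemma}

\begin{proposition}[Upper bound]\label{prop:upper}
For every fixed point $p$ we have $\limsup_{N\to\infty}f_N\le f_{\rm RS}(p)$.
\end{proposition}

\begin{proof}
Fix $\varepsilon>0$ and $s_0\in(0,1)$. Take $k$ from Lemma~\ref{lem:velocity}, and extend it to all symmetric matrices by first projecting on its convex domain.

\emph{Step 1: A random perturbation.} Let $e_1=I,e_2,\dots,e_d$ be a basis of the symmetric matrices that consists of positive semidefinite matrices. Let $U=\sum_aU_ae_a$, with $U_a$ independent and uniform on $[0,\delta]$. We choose $\delta>0$ so small that $\|U\|+\delta\le(1-s_0)\lambda_{\min}(C)$ always holds. On the region $0\le s\le s_0$, $\Lambda\succeq0$, $\Lambda^{gg}\preceq(s_0-s)C$, define
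\[
\bar F(s,\Lambda):=\EE_UF_N(s,\Lambda+U),\qquad \bar q(s,\Lambda):=\EE_Uq_N(s,\Lambda+U).
\]
For $0<\delta'\le\delta$, the average over $U_1$ of $\tr q_N(s,\Lambda+U+\delta'I)-\tr q_N(s,\Lambda+U)$ is at most $c\delta'/\delta$, because $\tr q_N$ is bounded. Apply Lemma~\ref{lem:overlap} with $\delta'$, and let $\delta'\to0$ after $N\to\infty$. With \eqref{eq:hom} this gives
\[
\partial_s\bar F=\tfrac12\EE_U\xi\big(q_N(s,\Lambda+U)\big)+o(1).
\]

Let $D_a$ be the martingale increments of $q_N(s,\Lambda+U)$ when $U_1,\dots,U_d$ are revealed in turn. Let $D_a'$ be obtained from $D_a$ by replacing $U_a$ with an independent copy. Since $\xi$ is a quadratic form,
\[
\EE_U\xi(q_N)-\xi(\bar q)=\sum_a\EE\,\xi(D_a)=\frac12\sum_a\EE\,\xi(D_a-D_a').
\]
By Lemma~\ref{lem:mono}, one of $\pm(D_a-D_a')$ is positive semidefinite. So the right side is non-negative, and
\begin{equation}\label{eq:super}
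\partial_s\bar F\ge\tfrac12\xi(\bar q)-o(1),\qquad\nabla_\Lambda\bar F=\tfrac12\bar q.
\end{equation}

\emph{Step 2: The adapted path.} For $0\le\tau\le s_0$ we take $s=s_0-\tau$ and solve
\begin{equation}\label{eq:ode}
\dot\Lambda(\tau)=Ap+k\big(\bar q(s_0-\tau,\Lambda(\tau))\big),\qquad\Lambda(0)=0.
\end{equation}
The right side is continuous, bounded and positive semidefinite, and its $gg$ block is at most $p^{xx}+(C-p^{xx})=C$. Thus the Euler polygons stay in the region of Step 1, and Peano's theorem gives a $C^1$ solution in that region.

We have $\bar q\cdot Ap-\xi(\bar q)=\xi(p)-\xi(\bar q-p)$. Also, by Lemma~\ref{lem:mono}, $\bar q$ is within $o(1)$ of the domain in Lemma~\ref{lem:velocity}. Hence \eqref{eq:super} gives
\begin{align*}
2\frac{d}{d\tau}\bar F(s_0-\tau,\Lambda(\tau))&\le\xi(p)+p\cdot k+\big\{(\bar q-p)\cdot k-\xi(\bar q-p)\big\}+o(1)\\
&\le\xi(p)+p\cdot k+\varepsilon+o(1).
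\end{align*}
Let $\bar k$ be the average of $k$ along the path, so that $\Lambda(s_0)=s_0(Ap+\bar k)$. Integrating, and using the Lipschitz bounds, we get
\[
F_N(1,0)\ge\psi(Ap+\bar k)-\tfrac12p\cdot\bar k-\tfrac12\xi(p)-\varepsilon-c_\varepsilon(1-s_0)-o(1),
\]
with $c_\varepsilon$ independent of $s_0$. Now $\bar k\succeq0$ and $\nabla\psi(Ap)=p/2$, so Lemma~\ref{lem:mono} gives $\psi(Ap+\bar k)\ge\psi(Ap)+\frac12p\cdot\bar k$. Let $N\to\infty$, then $s_0\to1$, and then $\varepsilon\to0$.
\end{proof}

\subsection{Lower bound}\label{sec:lower}

We now remove $n=n(N)$ sites. We let $n/N\to0$ so slowly that the error term of Lemma~\ref{lem:sum}, multiplied by $N$, is $o(n)$.

\begin{lemma}[Removing a few sites]\label{lem:cavity}
Let $s<1$ and $\Lambda=\lambda I$, with $0<\lambda<(1-s)\lambda_{\min}(C)$. Suppose that, along a sequence of values of $N$, the convex functions $\lambda'\mapsto F_N(s,\lambda'I)$ converge to a function that is differentiable at $\lambda$, and that $q_N(s,\Lambda)\to p$. Modify the homogeneous model by giving to the last $n$ sites a matrix $\Lambda'$ close to $\Lambda$ and an observation function $\sfy'$. Then, along this sequence,
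\begin{equation}\label{eq:cavity}
\EE\ln Z=(N-n)F_{N-n}(s,\Lambda)+n\Big\{\psi_{\sfy'}(\Lambda'+sAp)-\frac s2\xi(p)\Big\}+o(n),
\end{equation}
where $\psi_{\sfy'}$ is $\psi$ for the function $\sfy'$. Furthermore $p=\sfq(\Lambda+sAp)$.
\end{lemma}

\begin{proof}
For $\tau\in[0,1]$, give to the last $n$ sites the parameters
\[
r_i=\tau\sqrt s,\qquad\Lambda_i=\Lambda'+(1-\tau)sAp.
\]
These are admissible, because $r_i\bar r\le\tau s$ and $p^{xx}\preceq C$. At $\tau=1$ we have the modified model. At $\tau=0$ we have $n$ independent single-site problems, together with a homogeneous model of $N-n$ sites with parameter $s(1-n/N)$. We shall also use the homogeneous models of $N-n$ sites with parameter between $s(1-n/N)$ and $s$.

We claim that $\EE\langle|Q-p|^2\rangle\to0$, uniformly over all these models. Fix a small $\delta>0$. For any one of them, write $\tilde F(B)$ and $\tilde q(B)$ for $F$ and $q$ after a small symmetric matrix $B$ is added to every $\Lambda_i$. By Lemma~\ref{lem:sum} and \eqref{eq:FH}, $\tilde F(B)=F_N(s,\Lambda+B)+o(1)$. For $0\preceq\Delta\preceq I$, two uses of Lemma~\ref{lem:mono} give
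\[
\frac{\Delta\cdot\tilde q(0)}2\le\frac{\tilde F(\delta\Delta)-\tilde F(0)}\delta\le\frac{\Delta\cdot q_N(s,\Lambda+\delta I)}2+o(1).
\]
Arguing in the same way in the direction $-\Delta$, and at the point $\delta I$, we find
\[
q_N(s,\Lambda-\delta I)-o(1)I\preceq\tilde q(0)\preceq\tilde q(\delta I)\preceq q_N(s,\Lambda+2\delta I)+o(1)I.
\]
The matrix $q_N(s,\Lambda)$ lies between the same bounds. By the differentiability assumption, the trace of the difference of the bounds vanishes as $N\to\infty$ and then $\delta\to0$. Lemma~\ref{lem:overlap} now proves the claim.

Along the path in $\tau$ we have $Q_r=\sqrt s\,Q+O(n/N)$. So Lemma~\ref{lem:sum} gives
\[
\frac d{d\tau}\EE\ln Z=\frac s2\sum_{i>N-n}\EE\big\langle v_iv_i'^\tp\cdot A(Q-p)\big\rangle+o(n)=o(n).
\]
By \eqref{eq:hom} and the claim,
\[
(N-n)\big\{F_{N-n}(s,\Lambda)-F_{N-n}(s(1-n/N),\Lambda)\big\}=\tfrac12ns\,\xi(p)+o(n).
\]
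This proves \eqref{eq:cavity}.

For the last statement take $\sfy'=\sfy$ and $\Lambda'=\Lambda+\kappa\Delta$, with $\Delta\succeq0$. Then $\EE\ln Z$ is convex in $\kappa$. By exchangeability, its derivative at $\kappa=0$ is $\frac n2\Delta\cdot q_N(s,\Lambda)$. Hence \eqref{eq:cavity} implies
\[
\psi(\Lambda+sAp+\kappa\Delta)-\psi(\Lambda+sAp)\ge\tfrac12\kappa\,\Delta\cdot p
\]
for small $\kappa$ of either sign. Therefore $\Delta\cdot\sfq(\Lambda+sAp)=\Delta\cdot p$ for all $\Delta\succeq0$.
\end{proof}

\begin{proposition}[Lower bound]\label{prop:lower}
There is a fixed point $p$ such that $\liminf_{N\to\infty}f_N\ge f_{\rm RS}(p)$.
\end{proposition}

\begin{proof}
Fix $s<1$ and $\lambda_0=(1-s)\lambda_{\min}(C)/3$. Let $a_N$ be the average of $F_N(s,\lambda I)$ over $\lambda\in[\lambda_0,2\lambda_0]$, and let $a=\limsup a_N$. Then
\[
\limsup_{N\to\infty}\frac{Na_N-(N-n)a_{N-n}}n\ge a,
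\]
since otherwise a telescoping sum would give $\limsup a_N<a$. Choose a sequence that realises this upper limit and along which the functions $\lambda\mapsto F_N(s,\lambda I)$ converge. Their limit is convex, and so it is differentiable almost everywhere. The quotients
\[
n^{-1}\big\{NF_N(s,\lambda I)-(N-n)F_{N-n}(s,\lambda I)\big\}
\]
are uniformly bounded, by Lemma~\ref{lem:sum} applied to the paths of the previous proof with $p=0$. By Fatou's lemma, their upper limit is at least $a$ at some point of differentiability $\lambda_s\in[\lambda_0,2\lambda_0]$. Pass to a further sequence that realises it and along which $q_N(s,\lambda_sI)\to p_s$. Lemma~\ref{lem:cavity} gives
\[
a\le\psi(\lambda_sI+sAp_s)-\tfrac s2\xi(p_s),\qquad p_s=\sfq(\lambda_sI+sAp_s).
\]
Also $\limsup F_N(1,0)\le a+c(1-s)$. Let $s\to1$, and take for $p$ a limit point of $p_s$.
\end{proof}

\subsection{Proof of the sum rule}\label{sec:sumproof}

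Consider the operators $V_i:=(x_i,\nabla_{h_i})$, where $x_i$ acts by multiplication. All their components commute, because $x_i$ depends only on $\sigma_i$. Differentiating \eqref{eq:bracket}, with the heat equation for the block $K_i^{gg}$, gives
\begin{equation}\label{eq:rules}
\nabla_{u_i}[\phi]=[V_i\phi],\qquad\nabla_{K_i}[\phi]=\tfrac12[V_iV_i^\tp\phi],\qquad\frac{\partial[\phi]}{\partial J^r_{ij}}=[x_j\cdot\nabla_{h_i}\phi].
\end{equation}
For $a\in\mathbb{R}^N$ with average $\bar a$, put
\[
\cV_a:=\frac1N\sum_ia_iV_iV_i^\tp,\qquad\cD_a:=\sqrt N\,(\cV_a-\bar a\,\Gamma).
\]

We use the Gaussian interpolation formula. If $X$ is a centred Gaussian vector with covariance $R_\tau$, then $\frac d{d\tau}\EE\Theta_\tau(X)=\EE[\mathcal L\Theta_\tau(X)]$, where $\mathcal L=\partial_\tau+\frac12\dot R_\tau\cdot\nabla^2$. We take $X=(J^r,\bu)$ under $\EE_0$ and compute $\mathcal L[\phi]$ from \eqref{eq:rules}. The terms in $\dot\Lambda_i$ that come from $u_i$ and from $K_i$ cancel. By \eqref{eq:J}, the couplings contribute the operator
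\[
\frac1{2N}\sum_{i,j}\frac{d(r_ir_j)}{d\tau}\Big\{(x_j\cdot\nabla_{h_i})^2+\eta\,(x_j\cdot\nabla_{h_i})(x_i\cdot\nabla_{h_j})\Big\}=\frac N2\frac d{d\tau}\xi(\cV_r)=\frac N2\,\cV_{\dot r}\cdot A\cV_r.
\]
The rest of $\dot K_i$ contributes $-\frac N2(\bar r\,\cV_{\dot r}+\dot{\bar r}\,\cV_r)\cdot A\Gamma$. Since $\Gamma\cdot A\Gamma=2\eta\tr G^2=0$, these terms complete a product:
\begin{equation}\label{eq:L}
\mathcal L[\phi]=\tfrac12\big[\cD_{\dot r}\cdot A\cD_r\,\phi\big].
\end{equation}

Now $NF=\sum_{\by}\EE_0[Z\ln Z]$, and
\[
\mathcal L(Z\ln Z)=(1+\ln Z)\,\mathcal LZ+\tfrac12Z\,\dot R_\tau\cdot(\nabla\ln Z)(\nabla\ln Z)^\tp.
\]
We have $\nabla_{u_i}\ln Z=m_i$ and $\partial\ln Z/\partial J^r_{ij}=\langle x_j\cdot g_i\rangle$. So the same algebra shows that the second term yields the first two terms of \eqref{eq:sum}. The first term contributes $N^{-1}\EE[(1+\ln Z)D]$ to $\dot F$, where
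\[
D:=\frac{\cD_{\dot r}\cdot A\cD_r\bW}{2\bW}
\]
is evaluated at the true $(\bs,\bh)$. The total mass $\EE_0[\bW]=1$ is constant, so $\EE D=0$ by \eqref{eq:L}. The contribution is thus $N^{-1}\Cov(D,\ln Z)$. Section~\ref{sec:self} shows that $(\EE D^2)^{1/2}\le c\|r\|_\infty\|\dot r\|_\infty$, and Section~\ref{sec:free} shows that $\operatorname{Var}(\ln Z)=o(N^2)$. These two sections use nothing from the present one except \eqref{eq:L}. Lemma~\ref{lem:sum} follows. \qed

\section{Application to the Glauber dynamics of the SK model}\label{sec:glauber}

\subsection{Entropy after a quench: Setting and main result}

Fix $\beta\ge0$ and $b\in\mathbb{R}$, and let $J$ be as in \eqref{eq:J}. The SK model is the case $\eta=1$. Start from the uniform distribution on $\{-1,1\}^N$. Each spin $j$ is resampled at rate one, with mean
\[
\mu_j(\bs)=\tanh\Big(\beta\sum_{i\ne j}J_{ji}\sigma_i+b\Big).
\]
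Let $P_t$ be the law at time $t$ for the given $J$, and let $S_N(t)=-\sum_{\bs}P_t(\bs)\ln P_t(\bs)$.

For $T\ge1$, let $\cS_T(t)$ be the right side of \eqref{eq:main} for the following data. The states are $\sigma(k)\in\{-1,1\}$, the law $w_0$ is uniform, $x(k)=\sigma(k)$, $\sfy(\sigma)=\sigma(T)$, and
\begin{equation}\label{eq:lazy}
w_{k+1}(\sigma'|\,\cdot\,)=e^{-t/T}\mathbf 1\{\sigma'=\sigma(k)\}+(1-e^{-t/T})\,\frac{1+\sigma'\tanh(\beta h(k)+b)}2.
\end{equation}

\begin{thm}[Entropy of the Glauber dynamics]\label{thm:glauber}
For all $\eta\in[-1,1]$, $\beta\ge0$, $b\in\mathbb{R}$ and $t>0$, the limit $\cS(t)=\lim_{T\to\infty}\cS_T(t)$ exists, and
\[
\frac{S_N(t)}N\longrightarrow\cS(t)\qquad\text{in probability and in mean, as }N\to\infty.
\]
Moreover $|\cS(t)-\cS_T(t)|\le c\,T^{-1/2}\ln(T+1)$, where $c$ depends only on $\beta$, $b$ and $t$.
\end{thm}

\subsection{Proof of the entropy formula}

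The obvious coupling of the dynamics with its discretisation is of no use. A fraction $d$ of disagreeing spins changes the fields by $\sqrt d$, so disagreements appear at a rate that is not Lipschitz in $d$. We use instead a gradient estimate of Bakry--\'Emery type \cite{BE}, proved in Appendix~\ref{app:gradient}. A function $\phi$ on $\{-1,1\}^N$ is affine in each $\sigma_j$, and we call its slope $\partial_j\phi$. The generator is then $L\phi=\sum_j(\mu_j-\sigma_j)\partial_j\phi$.

\begin{lemma}[Gradient estimate]\label{lem:gradient}
If $\|J\|\le3$, then $\max_{\bs}\sum_j(\partial_je^{tL}\phi)^2\le e^{ct}\max_{\bs}\sum_j(\partial_j\phi)^2$, with $c=c(\beta)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:glauber}]
With probability tending to one, $\|J\|\le3$ and $\sum_jJ_{jj}^2\le3$. Fix such a $J$ and put $\delta=t/T$. Let $\tilde\bs$ be the process in which, during each interval $[k\delta,(k+1)\delta)$, spin $j$ is resampled at rate one with the frozen mean $\tilde\mu_j=\tanh(\beta(J\tilde\bs(k\delta))_j+b)$. At the times $k\delta$ this is exactly the parallel dynamics \eqref{eq:lazy}.

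Let $\phi$ be $1$-Lipschitz for the Hamming distance. Duhamel's formula gives
\[
\EE\phi(\tilde\bs(t))-\EE\phi(\bs(t))=\int_0^td\tau\;\EE\sum_j\big(\tilde\mu_j-\mu_j(\tilde\bs(\tau))\big)\big(\partial_je^{(t-\tau)L}\phi\big)(\tilde\bs(\tau)).
\]
On average at most $\delta N$ spins have been resampled since the last grid time. Therefore
\[
\EE\sum_j\big(\tilde\mu_j-\mu_j(\tilde\bs(\tau))\big)^2\le c(\delta N+1).
\]
By Cauchy--Schwarz and Lemma~\ref{lem:gradient}, the Duhamel integral is at most $cN(\delta+1/N)^{1/2}$. Kantorovich duality then gives a coupling of $\bs(t)$ and $\tilde\bs(t)$ in which the expected fraction $d$ of disagreements is at most $c(\delta+1/N)^{1/2}$. By Fano's inequality, applied site by site, the two entropies differ by at most $NH_2(d)$.

The entropy per spin of $\tilde\bs(t)$ given $J$ is the conditional expectation of $-N^{-1}\ln\PP(\bY|J)$. By Theorem~\ref{thm:main} it converges in probability to $\cS_T(t)$. Hence, for each $T$,
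\[
|S_N(t)/N-\cS_T(t)|\le c\,T^{-1/2}\ln(T+1)
\]
with probability tending to one. It follows that $\cS_T(t)$ is a Cauchy sequence. All the claims follow, since $0\le S_N(t)\le N\ln2$.
\end{proof}

\begin{remark}[Entropy production]
Let $\eta=1$, and let $\pi\propto e^{-E(\bs)}$ be the Gibbs measure, with $E(\bs)=-\frac\beta2\bs\cdot J\bs-b\sum_i\sigma_i$. The entropy produced up to time $t$ is
\[
D_{\rm KL}(P_0\|\pi)-D_{\rm KL}(P_t\|\pi)=S_N(t)-N\ln2-P_t(E)+P_0(E).
\]
Under the above coupling the mean energies differ by at most $cN\sqrt d$. For the discrete dynamics, run for one more step, $E/N$ converges by Proposition~\ref{prop:self} applied to truncations of $\sigma(T)h(T)$. So the entropy production per spin also has a limit at every temperature.
\end{remark}

\section{Application to the inference of hidden spins}\label{sec:hidden}

\subsection{Partially observed networks: Setting and result}

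We return to the setting of Theorem~\ref{thm:main}. Each site is now \emph{visible} with probability $\rho\in(0,1)$, independently of everything else, and the set of visible sites is known. A visible site reveals its whole trajectory. A hidden site reveals only $\sfy(\sigma_i)$, which may be nothing. The kinetic Ising model of \cite{BRO} corresponds to uniform initial spins, $x=\sigma$ and $w_{t+1}(\sigma'|\,\cdot\,)=\frac12(1+\sigma'\tanh\beta h(t))$.

Append the mark of a site to $\sigma(T)$ and subtract its entropy. Theorem~\ref{thm:main} then gives the limit $f(\rho)$ of the entropy per site of the observations, given $J$ and the marks. In \eqref{eq:main} one simply replaces $\psi$ and $\sfq$ by their averages over the two kinds of site. The function $f$ is concave, as the proof below recalls, and so it is differentiable outside a countable set.

Let $\nu_N$ be the posterior distribution of the trajectory of a given hidden site. It is a random element of a fixed simplex.

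\begin{thm}[Posterior of a hidden site]\label{thm:hidden}
Let $\eta\in[-1,1]$, and suppose that $f$ is differentiable at $\rho$. Then there is a minimiser $p$ in \eqref{eq:main} such that $\nu_N$ converges in law to the posterior distribution of $\sigma$ given $(\sfy(\sigma),u)$ in the single-site problem with $\Lambda=Ap$.
\end{thm}

In particular the Bayes risk converges for every loss function. For Ising spins, the optimal probability of error at time $t$ tends to $\frac12\big(1-\EE\big|\EE[\sigma(t)|\sfy(\sigma),u]\big|\big)$.

\begin{remark}[Independent couplings]
Take $\eta=0$ in the kinetic Ising model. Then $C=I$, and $A$ ignores the mixed blocks. For diagonal $\Lambda$, the single-site problem splits, given the mark, into independent problems for the pairs $(h(t-1),\sigma(t))$. So the map $p\mapsto\sfq(Ap)$ keeps the $xx$ and $gg$ blocks diagonal, and on such matrices it reduces to the scalar equations of \cite{BRO}. By Lemma~\ref{lem:mono}, every fixed point lies between the limits of the iterations started from $0$ and from $\Sigma$, and both limits are of this form. Whenever the scalar equations have a unique solution, Theorem~\ref{thm:hidden} therefore confirms the prediction of \cite{BRO}.
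\end{remark}

\subsection{Proof of the convergence of the posterior}

A \emph{probe} is a random bit $z$ with $\PP(z=1|\sigma)=\alpha(\sigma)\in(0,1)$. We let $\alpha$ range over a countable dense set. We take $n(N)/N\to0$ slowly enough for Lemma~\ref{lem:cavity} to apply to each of these probes.

Fix a probe. In the homogeneous model with parameters $(s,\Lambda)$, let a site be visible with probability $\rho$, reveal $(\sfy(\sigma_i),z_i)$ with probability $\kappa$, and reveal only $\sfy(\sigma_i)$ otherwise. Let $f_N^{s,\Lambda}(\rho,\kappa)$ be the entropy per site of these observations, given $J$, $\bu$ and the marks. By Theorem~\ref{thm:main}, $f_N^{1,0}$ has a limit $f(\rho,\kappa)$, and $f(\rho,0)=f(\rho)$. By \eqref{eq:hom} and \eqref{eq:FH},
\begin{equation}\label{eq:close}
|f_N^{s,\Lambda}(\rho,\kappa)-f(\rho,\kappa)|\le c(1-s+|\Lambda|)+o(1).
\end{equation}

Let $\mathcal O$ consist of $J$, $\bu$, $\sfy(\sigma_1)$ and the observations of all other sites. By exchangeability,
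\[
e(\rho,\kappa):=\partial_\rho f_N^{s,\Lambda}=H(\sigma_1|\mathcal O),\qquad e_z(\rho,\kappa):=\partial_\kappa f_N^{s,\Lambda}=H(z_1|\mathcal O).
\]
Both quantities decrease when the other sites reveal more. This gives the concavity in $\rho$. By data processing, $e_z$ decreases by no more than $e$ does. Hence, for small $\kappa>0$, the interval $\mathcal I=[e_z(\rho+\kappa,0),e_z(\rho-\kappa,0)]$ has length at most $e(\rho-\kappa,0)-e(\rho+\kappa,0)$. By concavity and \eqref{eq:close}, this is at most $\Omega(\kappa)+c(1-s+|\Lambda|)/\kappa+o(1)$, where
\[
\Omega(\kappa):=\frac{f(\rho-\kappa)-f(\rho-2\kappa)}\kappa-\frac{f(\rho+2\kappa)-f(\rho+\kappa)}\kappa.
\]
Differentiability at $\rho$ gives $\Omega(\kappa)\to0$ as $\kappa\to0$. The interval $\mathcal I$ contains $e_z(\rho,\kappa')$ for $0\le\kappa'\le\kappa$, and therefore also the quotient $\{f_N^{s,\Lambda}(\rho,\kappa)-f_N^{s,\Lambda}(\rho,0)\}/\kappa$.

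First take $(s,\Lambda)=(1,0)$. Then $e_z(\rho,0)=\EE H_2(\nu_N\cdot\alpha)$. Letting $N\to\infty$ and then $\kappa\to0$, we obtain
\begin{equation}\label{eq:probe}
\lim_{N\to\infty}\EE H_2(\nu_N\cdot\alpha)=\lim_{\kappa\downarrow0}\frac{f(\rho,\kappa)-f(\rho,0)}\kappa.
\end{equation}

Next take $\Lambda=\lambda_sI$ and the sequence of $N$ from the proof of Proposition~\ref{prop:lower}. These do not depend on the probe. Compare the model in which the last $n$ sites reveal only $\sfy(\sigma_i)$ with the one in which they also reveal $z_i$. By \eqref{eq:FH} and \eqref{eq:cavity}, the entropies differ by $n\,H(z|\sfy(\sigma),u)+o(n)$, computed in the single-site problem with matrix $\lambda_sI+sAp_s$. By the chain rule, the same difference is a sum of $n$ conditional entropies of single probes. Each of them is within $o(1)$ of $\mathcal I$. Indeed the sites are exchangeable, and the conditioning involves $\rho N+o(N)$ visible sites and $o(N)$ probes.

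Now let $s\to1$ along a sequence on which $p_s\to p$, and then let $\kappa\to0$. The matrix $p$ is a minimiser, by Propositions~\ref{prop:upper} and \ref{prop:lower}. We find that the right side of \eqref{eq:probe} equals $\EE H_2(\nu\cdot\alpha)$, where $\nu$ is the single-site posterior for $\Lambda=Ap$.

Thus every limit in law $\nu'$ of $\nu_N$ satisfies $\EE H_2(\nu'\cdot\alpha)=\EE H_2(\nu\cdot\alpha)$, and by continuity this holds for all $\alpha$. Take $\alpha=\frac13+\varepsilon\phi$ and expand in $\varepsilon$. No derivative of $H_2$ vanishes at $\frac13$, so $\nu'\cdot\phi$ and $\nu\cdot\phi$ have the same moments for every $\phi$. Hence $\nu'$ and $\nu$ have the same law. \qed

\section{Concentration of overlaps}\label{sec:overlap}

Concentration of overlap matrices under a Gaussian perturbation is known for static inference problems \cite{Barbier}. Here the vector $v$ includes the response, and we need the estimate at a given value of the parameters, so we give a direct proof.

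Consider an admissible segment $\Lambda_i+\lambda\Delta_i$, with $\Delta_i\succeq0$ and $0\le\lambda\le\delta$. Under $\EE_0$, realise $u_i(\lambda)-u_i(0)$ as independent Brownian motions with covariances $\Delta_i$. Since $K_i$ decreases at the rate $\Delta_i$, the rules \eqref{eq:rules} show that $Z$ and $Z\langle\phi\rangle$ are martingales in $\lambda$, for every smooth $\phi$ that is bounded with bounded derivatives. Weight the paths by the final value of $Z$. At each $\lambda$ this gives the true law of the observations, and $\langle\phi\rangle$ becomes a martingale. The formulas of Girsanov and It\^o give, with independent standard Brownian motions $B_j$,
\begin{align}
d\ln Z&=\sum_jm_j\cdot\Delta_j^{1/2}dB_j+\frac12\sum_jm_j\cdot\Delta_jm_j\,d\lambda,\label{eq:ito1}\\
dm_i&=\sum_j(\nabla_{u_j}m_i)\,\Delta_j^{1/2}dB_j.\label{eq:ito2}
\end{align}
For $j\ne i$, \eqref{eq:rules} gives $\nabla_{u_j}m_i=\langle v_iv_j^\tp\rangle-m_im_j^\tp$.

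\subsubsection*{Proof of Lemma~\ref{lem:mono}}
Since $m_i$ is a martingale, $\EE[m_im_i^\tp]$ increases. Convexity then follows from \eqref{eq:sum}. Finally, $q\preceq N^{-1}\sum_i\EE[v_iv_i^\tp]$, and the right side is $\Sigma+o(1)$ by Proposition~\ref{prop:self}. \qed

\subsubsection*{Proof of Lemma~\ref{lem:overlap}}
Take $\Delta_i=\Delta$ with $0\preceq\Delta\preceq I$, and put $R_\lambda=\langle Q\rangle=N^{-1}\sum_im_im_i^\tp$. By the martingale property and Lemma~\ref{lem:mono}, $N^{-1}\sum_i\EE|m_i(\lambda)-m_i(0)|^2\le\omega$. Hence
\begin{equation}\label{eq:R}
\EE|R_\lambda-R_0|\le c\sqrt\omega,\qquad0\le\lambda\le\delta.
\end{equation}
Integrate \eqref{eq:ito1} and divide by $N$. The stochastic integral becomes $O(N^{-1/2})$ in $L^2$. By Proposition~\ref{prop:free}, the two end values of $N^{-1}\ln Z$ are within $o(1)$ of constants in $L^2$. With \eqref{eq:R}, it follows that $\Delta\cdot R_0$ is within $c\sqrt\omega+o(1)$ of a constant in $L^1$. The matrices $\Delta$ span the symmetric matrices, so
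\begin{equation}\label{eq:quenched}
\EE|R_0-q|\le c\sqrt\omega+o(1).
\end{equation}

Now take $\Delta=I$. The $m_i$ are bounded, so \eqref{eq:ito2} gives
\[
\int_0^\delta d\lambda\sum_{i\ne j}\EE\big|\langle v_iv_j^\tp\rangle-m_im_j^\tp\big|^2\le cN.
\]
Choose a $\lambda$ at which the integrand is at most $cN/\delta$. We have
\[
\langle|Q|^2\rangle=\frac1{N^2}\sum_{i,j}\langle v_i\cdot v_j\rangle^2,\qquad|R_\lambda|^2=\frac1{N^2}\sum_{i,j}(m_i\cdot m_j)^2.
\]
At the chosen $\lambda$ these two quantities differ by $o(1)$ in mean. The first one is a submartingale. So at the starting point of the segment,
\[
\EE\langle|Q|^2\rangle\le\EE|R_\lambda|^2+o(1)\le|q|^2+c\sqrt\omega+o(1),
\]
by \eqref{eq:R} and \eqref{eq:quenched}. This is the claim, since $\EE\langle Q\rangle=q$. \qed

\section{Concentration of self-overlaps}\label{sec:self}

The sum rule requires dynamical mean-field theory on the scale of the central limit theorem, uniformly over the interpolating models.

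\begin{proposition}[Concentration of empirical averages]\label{prop:self}
Let $\phi(\sigma,h)$ be smooth and bounded, with bounded derivatives of each order. There is a constant $M$ such that, for all $N$, all admissible parameters, all $a\in[-1,1]^N$ and all $\theta\ge1$, the sum
\[
S=\frac1{\sqrt N}\sum_ia_i\big(\phi(\sigma_i,h_i)-\EE_*\phi\big)
\]
satisfies $\PP(|S|\ge M\theta)\le4e^{-\theta^2}$.
\end{proposition}

\begin{proof}
We may take all $\Lambda_i=0$. We may also assume $\theta\le\sqrt N$, since $|S|\le c\sqrt N$. Say that $\phi$ has level $t$ if it depends only on the states up to time $t$ and the fields up to time $t-1$. Say that it has level $t^+$ if it may also depend on $h(t)$. We use induction on the level. Level $0$ is Hoeffding's inequality.

\emph{From $t^+$ to $t+1$.} Subtract from $\phi$ its average over $\sigma(t+1)$ under $w_{t+1}$, which has level $t^+$. Given the past and the Gaussian variables, the remainders at the different sites are independent, bounded and centred. Hoeffding's inequality applies to them.

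\emph{From $t$ to $t^+$.} Stop the dynamics at time $t$ and keep the fields up to time $t$. Identity \eqref{eq:L} holds for this system, with $W_t$ in place of $W$ and with the leading blocks of $C$ and $G$. Put $\Xi=\cD_r\bW/\bW$. Its entries are sums of the form $S$, built from the entries of
\[
xx^\tp,\qquad x(\nabla\ln W_t)^\tp,\qquad\nabla^2W_t/W_t.
\]
These functions have level $t$. By the martingale properties noted after \eqref{eq:dmft}, their means under $\EE_*$ are the blocks of $\Gamma$. The induction hypothesis thus gives $\EE e^{|\Xi|^2/c}\le2$, in each of the models with parameters $\tau r$, $0\le\tau\le1$.

Let $\chi=(1+e^{-\theta(S-M\theta)})^{-1}$. The first two derivatives of $\chi$ in $S$ are at most $\theta\chi$ and $\theta^2\chi$ in absolute value. We claim that
\begin{equation}\label{eq:DD}
\big|\cD_r\cdot A\cD_r(\chi\bW)\big|\le c\,(\theta^2+|\Xi|^2)\,\chi\bW,
\end{equation}
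with $c$ independent of $M$. By \eqref{eq:xi} there are two kinds of term.

The first kind is $\cD_r^{xx}\cdot\cD_r^{gg}$. Here $\cD_r^{xx}$ multiplies by $\Xi^{xx}$. The first and second derivatives of $\chi$ in a given $h_i$ are $O(\theta\chi/\sqrt N)$, because $\theta\le\sqrt N$. So $\cD_r^{gg}(\chi\bW)=O(|\Xi|+\theta)\chi\bW$.

The second kind is a product of two entries of $\cD_r^{xg}$. After conjugation by $\bW$, such an entry is the sum of an entry of $\Xi$ and a derivation $N^{-1/2}\sum_ir_ix_i(t')\,\partial/\partial h_i(t'')$. Applied once or twice to $S$ or to an entry of $\Xi$, these derivations give bounded functions. This proves \eqref{eq:DD}.

Let $P(\tau)$ be the expectation of $\chi$ in the model $\tau r$, and let $\ell=\ln(1/P)$. Since $\chi\le1$, Jensen's inequality gives
\[
\frac{\EE[\chi|\Xi|^2]}{cP}\le\ln\frac{\EE[\chi e^{|\Xi|^2/c}]}P\le\ln2+\ell.
\]
By \eqref{eq:L} and \eqref{eq:DD}, $|\ell'|\le c(\theta^2+\ell)$. Hence $\ell(1)+\theta^2\ge e^{-c}\ell(0)$. At $\tau=0$ the sites are independent copies of the mean-field process. So $P(0)\le e^{-M\theta^2}\EE e^{\theta S}\le e^{-(M-c)\theta^2}$. For $M$ large we get $\ell(1)\ge\theta^2$, and therefore $\PP(S\ge M\theta)\le2P(1)\le2e^{-\theta^2}$. The same argument applies to $-S$.
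\end{proof}

We can now bound the variable $D$ of Section~\ref{sec:sumproof}. For $a,a'\in[-1,1]^N$, the computation behind \eqref{eq:DD}, with $\chi=1$ and the full weight $W$, gives
\[
\Big|\frac{\cD_a\cdot A\cD_{a'}\bW}{\bW}\Big|\le c\Big(1+\Big|\frac{\cD_a\bW}{\bW}\Big|^2+\Big|\frac{\cD_{a'}\bW}{\bW}\Big|^2\Big).
\]
The right side is bounded in $L^2$ by Proposition~\ref{prop:self}. By bilinearity, $(\EE D^2)^{1/2}\le c\|r\|_\infty\|\dot r\|_\infty$.

\section{Concentration of the free energy}\label{sec:free}

\begin{proposition}[Concentration of $\ln Z$]\label{prop:free}
We have $N^{-2}\operatorname{Var}(\ln Z)=o(1)$.
\end{proposition}

\begin{proof}
We write the whole sample as a function of one standard Gaussian vector $X$. The matrix $\sqrt NJ$ and the vectors $\tilde u_i,\zeta_i$ are linear functions of $X$ with bounded norm. The state $\sigma_i(t)$ is drawn by comparing a uniform variable $U_{it}$ with the partial sums of $w_t$, which we call thresholds. Each $U_{it}$ is the normal distribution function applied to a separate coordinate of $X$. We show that $N^{-1}\ln Z$ is almost constant on the ball $\mathcal B$ of radius $N^{1/4}$ around a typical $X$. Primes refer to a point $X'\in\mathcal B$.

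\emph{Step 1: Stability of the trajectories.} Let $d_t$ be the supremum over $\mathcal B$ of the fraction of sites whose two trajectories differ somewhere up to time $t$. Put $d_{-1}=0$. By \eqref{eq:fields},
\[
\frac1N\sum_i\sum_{t'\le t}|h_i(t')-h_i'(t')|^2\le c(1+\|J\|^2)(d_t+N^{-1/2}).
\]
For $\kappa>0$, let $b_t$ be the fraction of sites at which $U_{it}$ is within $\kappa$ of a threshold, in the sample $X$. The variable $U_{it}$ is independent of its thresholds, so $\EE b_t\le c\kappa$. At any other site, a first disagreement at time $t$ requires $U_{it}$ or a threshold to move by at least $\kappa/2$. The thresholds are Lipschitz in the fields. Hence
\[
d_t\le d_{t-1}+b_t+c\kappa^{-2}(1+\|J\|^2)(d_{t-1}+N^{-1/2}).
\]
Since $\|J\|$ is bounded in probability and $\kappa$ is arbitrary, induction shows that $d_T\to0$ in probability. Consequently the supremum over $\mathcal B$ of $|\bu-\bu'|/\sqrt N$ also tends to zero in probability.

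\emph{Step 2: Continuity of $\ln Z$.} Put $R=1+\|J\|+|\bu|/\sqrt N$. The function $h\mapsto\ln\EE_\zeta W(\sigma|h+\zeta)$ is Lipschitz, and it is bounded by $c(1+|h|)$ in absolute value. Consider the logarithm of the term of $Z$ that corresponds to a configuration $\bs$ in \eqref{eq:bracket}. By Cauchy--Schwarz it has three properties:
\begin{itemize}
\item it is at most $cRN$ in absolute value;
\item it changes by at most $cRN\sqrt d$ when $\bs$ is modified at $dN$ sites;
\item it changes by at most $cN\|J-J'\|+c\sqrt N|\bu-\bu'|$ when $(J,\bu)$ is replaced by $(J',\bu')$.
\end{itemize}
At the sites where $Y_i\ne Y_i'$, replace $\sigma_i$ by a fixed trajectory that produces $Y_i'$. This maps the configurations compatible with $\bY$ to configurations compatible with $\bY'$, and the map is at most $e^{cd_TN}$-to-one. The same holds with the two samples exchanged. Therefore
\[
\frac{|\ln Z-\ln Z'|}N\le cR\sqrt{d_T}+c\|J-J'\|+c\,\frac{|\bu-\bu'|}{\sqrt N}.
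\]
So the oscillation of $N^{-1}\ln Z$ on $\mathcal B$ tends to zero in probability.

\emph{Step 3: Isoperimetry.} By the Gaussian isoperimetric inequality, with probability tending to one, $\mathcal B$ meets both the set where $\ln Z$ is at least its median and the set where it is at most its median. Thus $N^{-1}\ln Z$ minus its median tends to zero in probability. Since $|\ln Z|\le cRN$ and $R$ has bounded moments, the convergence also holds in $L^2$. All the estimates are uniform in the parameters and the observation functions.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:velocity}}\label{app:velocity}

Put $P=\Sigma-p\succeq0$ and $d=q-p\preceq P$. It is enough to find, for each $q$, one matrix $k\succeq0$ with $k^{gg}\preceq P^{xx}$ and $d\cdot k<\xi(d)+\varepsilon$. Indeed this inequality is open in $q$, and all the conditions are convex in $k$. A partition of unity then gives a continuous choice.

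If $a\cdot d^{xx}a<0$ for some vector $a$, take for $k$ a large multiple of $(a,0)(a,0)^\tp$.

Otherwise $d^{xx}\succeq0$. For $0<\theta<1$ put $e=(1-\theta)d+\theta P$, so that $d\preceq e\preceq P$ and $e^{xx}\succeq\theta P^{xx}$. Suppose that $e^{xx}a=0$. Then the quadratic forms of the positive semidefinite matrices $P$ and $P-e$ vanish at $(a,0)$. Both matrices therefore annihilate $(a,0)$, and so $e^{gx}a=0$. It follows that $e^{xg}=e^{xx}B$ for some matrix $B$. Define
\[
e_0=\begin{pmatrix}I\\B^\tp\end{pmatrix}e^{xx}\begin{pmatrix}I&B\end{pmatrix},\qquad
k=\begin{pmatrix}-B\\I\end{pmatrix}e^{xx}\begin{pmatrix}-B^\tp&I\end{pmatrix}.
\]
Both are positive semidefinite, $e_0\cdot k=0$, and $k^{gg}=e^{xx}\preceq P^{xx}$. The matrices $e$ and $e_0$ differ only in their $gg$ blocks, by some matrix $S$. Hence
\[
d\cdot k\le e\cdot k=S\cdot e^{xx}=\xi(e)-\xi(e_0)\le\xi(e).
\]
For small $\theta$ the right side is less than $\xi(d)+\varepsilon$. \qed

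\section{Proof of Lemma~\ref{lem:gradient}}\label{app:gradient}

Let $\gamma_j=(1-\sigma_j\mu_j)/2$ be the flip rate of spin $j$. For any function $\phi$,
\begin{align*}
L(\phi^2)-2\phi L\phi&=4\sum_j\gamma_j(\partial_j\phi)^2,\\
\partial_iL\phi-L\partial_i\phi&=-\partial_i\phi+\sum_j(\partial_i\mu_j)\big(\partial_j\phi-2\sigma_i\,\partial_i\partial_j\phi\big).
\end{align*}
The second identity follows from the product rule $\partial_i(\phi\chi)=\phi\,\partial_i\chi+(\partial_i\phi)(\chi-2\sigma_i\partial_i\chi)$. Let $\phi_t=e^{tL}\phi$ and $\Phi_t=\sum_i(\partial_i\phi_t)^2$. Then
\begin{align*}
\Big(\frac d{dt}-L\Big)\Phi_t&\le\sum_{i,j}\Big\{2(\partial_i\phi_t)(\partial_i\mu_j)(\partial_j\phi_t)+4\big|(\partial_i\phi_t)(\partial_i\mu_j)(\partial_i\partial_j\phi_t)\big|-4\gamma_j(\partial_i\partial_j\phi_t)^2\Big\}\\
&\le\Big\{2\big\|(\partial_i\mu_j)_{i,j}\big\|+\max_i\sum_j\frac{(\partial_i\mu_j)^2}{\gamma_j}\Big\}\Phi_t.
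\end{align*}

We have $\partial_j\mu_j=0$. For $i\ne j$, Taylor's formula gives $\partial_i\mu_j=\beta(1-\mu_j^2)J_{ji}+O(J_{ji}^2)$. The rows and columns of the matrix $(J_{ji}^2)$ have sums at most $\|J\|^2$. So, by Schur's test, the first term in braces is bounded by a constant.

Next, $\ln\tanh'$ is $2$-Lipschitz and $1-\mu_j^2\le4\gamma_j$. Hence $|\partial_i\mu_j|\le4\beta|J_{ji}|e^{4\beta|J_{ji}|}\gamma_j$, and the second term in braces is at most $c\max_i\sum_jJ_{ji}^2\le9c$.

Thus $(\frac d{dt}-L)\Phi_t\le c\,\Phi_t$, and the maximum principle gives the lemma. \qed

\end{document}
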